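# Certification of Instanton Floer Complexes: An Algorithm over the Integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article proves that instanton Floer homology with integer coefficients is computable from a triangulation. The result covers Floer's groups of integral homology spheres, the groups of nontrivial admissible bundles, and the framed instanton homology of every closed oriented three-manifold. The algorithm searches for approximate instantons and certifies them by their residuals, following the method by which Platzer and Qian turn numerical solutions of compact initial value problems into proofs. The main difficulty is to certify that no instanton has been missed, because instantons might concentrate at arbitrarily small scales or linger for arbitrarily long times. A finite test on connections with holes bounds both effects. The test succeeds whenever the perturbation is regular, and regularity itself never has to be decided.

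## 1 Introduction

Instanton Floer homology [Fl88, Do02] is the oldest Floer theory of three-manifolds and the one most closely tied to the fundamental group. It underlies, for example, the proof that Khovanov homology detects the unknot [KM11b]. Its generators are perturbed flat connections on a manifold $Y$, and its differential counts solutions of the anti-self-duality equation on $\mathbb R\times Y$. Heegaard Floer homology has long had general algorithms [SW10, MOT09]. Instanton homology has been calculated only for special families, and no algorithm for arbitrary manifolds appears to be known.

This article gives such an algorithm. The method comes from the verification of differential equations. Platzer and Qian [PQ24] prove open properties of compact families of initial value problems in three steps. They compute an approximate solution, which need not be trusted. They use its small error to trap the true solution in a tube. Finally, they show by compactness that a search for such a certificate succeeds whenever the property is true. They first assume a bound on the solution, and then obtain that bound from another certificate.

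Instantons are the flow lines of a gradient equation, which suggests the same plan. Three obstacles arise. The initial value problem is ill posed, so the tube must come from inverting an elliptic operator instead of from Grönwall's inequality. Instantons can bubble or break, so they do not come in an evidently compact family. And the complex is defined only for a generic perturbation, which an algorithm cannot simply be assumed to possess.

Call $(Y,w)$, with $w\in H^2(Y;\mathbb Z)$, *admissible* if $Y$ is an integral homology sphere or if $w$ is odd on some class in $H_2(Y;\mathbb Z)$. The main results are as follows.

1. **Computability of instanton homology** (Theorem 5.4). An algorithm computes $I_*(Y,w;\mathbb Z)$, with its relative $\mathbb Z/8$-grading, from a triangulation of any admissible pair. Consequently, framed instanton homology over $\mathbb Z$ and the dimension of instanton knot homology are computable.

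2. **Completeness under curvature constraints** (Theorem 4.8). Given a scale at which curvature does not concentrate, and a time after which little energy remains, all instantons between generators of adjacent degrees can be listed, each exactly once.

3. **Provable curvature constraints** (Theorem 5.1). Such a scale and such a time can always be computed.

## 2 Related Work

***Algorithms for Floer theories***: Sarkar and Wang [SW10] gave an algorithm for the hat version of Heegaard Floer homology. Manolescu, Ozsváth and Thurston [MOT09] treated the other versions modulo two; see the survey [Ma26]. Monopole Floer homology inherits these algorithms through its isomorphism with Heegaard Floer homology [KLT20]. They rest on combinatorial counts of holomorphic curves, for which no instanton counterpart is known.

***Calculations of instanton homology***: The closest earlier results concern Seifert fibered homology spheres [FS90], almost-rational plumbings [ABDS22], surgery formulae [LY22], and upper bounds from Heegaard diagrams [BLY23]. Kronheimer and Mrowka conjectured that sutured instanton and Heegaard Floer homology agree over $\mathbb C$ [KM10]. That statement does not determine the integral groups, which have torsion absent from Heegaard Floer homology [Bh23]. The present algorithm uses no comparison with another theory.

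***Certified numerics***: The search for certified approximants, and the division into a constrained and an unconstrained problem, are taken from [PQ24]. Newton–Kantorovich validation is classical [NPW19]. Finite truncations with controlled tails are used in [ZM01], and [BGLV24] validates critical points and relative indices for a Morse–Floer theory of an elliptic equation. The gauge-theoretic analysis used below is due to Uhlenbeck, Floer, Donaldson, Kronheimer and Mrowka. The new ingredient is a terminating procedure that certifies the *completeness* of a list of instantons in the presence of possible bubbling.

***Limitations***: The algorithm consists of searches that are proved to terminate. No bound on its running time is claimed, and it is not a combinatorial formula.

## 3 Preliminaries

### 3.1 Instanton Floer Homology

Let $Y$ be a closed, connected, oriented Riemannian three-manifold, with $(Y,w)$ admissible. Let $E$ be a Hermitian bundle of rank two with $c_1(E)=w$. Fix a connection $B_0$, equal to the trivial connection $\theta$ when $Y$ is a homology sphere.

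All connections have the same determinant as $B_0$, so they differ from it by forms with values in $\mathfrak g=\mathfrak{su}(E)$. The letter $F$ denotes traceless curvature. Gauge transformations have determinant one, and their homotopy classes are classified by an integer degree. The Chern–Simons functional $\mathrm{CS}$ has gradient $*F_B$. A gauge transformation changes it by $\kappa=4\pi^2$ times the degree.

A *cylinder function* has the form
$$B\longmapsto\int_{D^2}\varphi\big(\mathrm{Hol}_{q_1(\cdot,z)}B,\dots,\mathrm{Hol}_{q_l(\cdot,z)}B\big)\,\mu(z).$$
Here the $q_j:S^1\times D^2\to Y$ are immersions agreeing near the base disc, $\varphi$ is conjugation invariant, and $\mu$ is a bump form. Fix a dense sequence $(f_i)$ of cylinder functions. A perturbation $\omega=(\omega_i)$ defines $f=\sum\omega_if_i$, whose gradient is denoted $V$. It satisfies
$$\|V(B)\|_\infty\le C_1,\qquad \|DV_Bb\|_p\le C_1\|b\|_p,\qquad \|D^2V_B(b,b')\|_p\le C_1\|b\|_{p_1}\|b'\|_{p_2}\tag{1}$$
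for $1/p=1/p_1+1/p_2$. Put $\mathcal L=\mathrm{CS}+f$ and $g(B)=*F_B+V(B)$.

For a connection $A=B(t)+c(t)\,dt$ on a cylinder, write $\dot A=\partial_tB-d_Bc$. It is a *solution* if
$$S(A):=\dot A+g(B)=0.$$
Its *energy* on a region is $\int|\dot A|^2$. For a solution, the energy on a time interval equals the drop in $\mathcal L$. A *trajectory* is a solution on $\mathbb R\times Y$ of finite energy. Solutions satisfy the pointwise bound
$$|\dot A+*F_B|\le C_1,\tag{2}$$
which bounds the self-dual curvature $F_A^+$ and implies $|F_A|^2\le3|\dot A|^2+2C_1^2$.

The linearizations, with gauge fixing, act on pairs consisting of a 1-form $b$ and a 0-form $\xi$:
$$H_B(b,\xi)=(*d_Bb+DV_Bb-d_B\xi,\ -d_B^*b),\qquad D_A=\partial_t+[c,\cdot]+H_{B(t)}.$$
Let $H_0$ be $H_{B_0}$ with the term $DV$ omitted. At $\theta$, we replace $H_\theta$ by $H_\theta+\Pi$, where $\Pi$ projects onto the constant 0-forms.

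An *orbit* is a critical point modulo all gauge transformations. A *lift* is a critical point modulo those of degree zero. A lift is determined by its orbit and its value of $\mathcal L$.

The following known facts are used. Sobolev spaces are written $L^p_k$.

**(F1) Local regularity** [Uh82]. There are universal constants $\varepsilon_0\in(0,1)$ and $C_0$ with the following property. Give the ball of radius 2 in $\mathbb R^4$ a metric within $\varepsilon_0$ of the Euclidean one in $C^2$. Every $L^8_1$ connection on it with $\int|F|^2\le\varepsilon_0$ and $|F^+|\le1$ has a gauge in which its $L^8_1$ norm on the ball of radius $3/2$ is at most $C_0$. This is Uhlenbeck's Coulomb gauge followed by the $L^p$ estimates for $d^*\oplus d^+$.

**(F2) Compactness** [Uh82, Uh85, Kr05]. Consider $L^8_1$ connections of bounded energy satisfying (2), on open sets that exhaust a cylinder minus finitely many points. After gauge transformations, a subsequence converges off a finite set, locally uniformly and weakly in $L^8_{1,\mathrm{loc}}$. In a suitable gauge the limit extends over that set as an $L^8_{1,\mathrm{loc}}$ connection.

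The remaining facts hold for $\omega$ in a Banach space of rapidly decaying sequences [Fl88; Do02, Chs. 4–5; KM11a, §3; KM11b, §3].

**(F3) Smoothness.** Solutions of class $L^8_1$ are gauge equivalent to smooth ones. Solutions of class $L^3_1$ in Coulomb gauge relative to a smooth connection are smooth.

**(F4) Regular perturbations.** Consider a convex neighbourhood of $\omega=0$ in which there is no reducible critical point, except for a nondegenerate $\theta$. The *regular* perturbations are dense in it. They have these properties:

- There are finitely many critical orbits, and $H_\gamma$ is invertible at each.
- Every trajectory converges exponentially at both ends, in a suitable gauge, to critical points.
- Spectral flow gives the lifts an integer grading $\mathrm{gr}$, up to a common shift. Raising $\mathcal L$ by $\kappa$ within an orbit raises $\mathrm{gr}$ by 8. Along a nonconstant trajectory, $\mathrm{gr}$ drops by at least 1.
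- For irreducible lifts $\alpha,\beta$, the operator $D_A$ has index $\mathrm{gr}\,\alpha-\mathrm{gr}\,\beta$. If this is 1, there are finitely many trajectories up to gauge and translation. For each, $D_A$ is onto and its kernel is spanned by $(\dot A,0)$.

**(F5) The complex.** The Floer complex is free on the irreducible lifts, and its differential counts these trajectories with signs. The signs compare $(\dot A,0)$ with a *coherent orientation*, meaning orientations of the determinant lines of the $D_A$ that are compatible with gluing. Two coherent orientations differ by changing signs of generators. The homology is 8-periodic and equals $I_*(Y,w;\mathbb Z)$.

### 3.2 Computable Analysis

Appendix A constructs from a triangulation a metric, a bundle and a connection $B_0$ with computable derivatives of all orders. It also provides:

- enumerated dense families of smooth *explicit* forms and gauge transformations;
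- a norm $\|\omega\|=\sum w_i|\omega_i|$, with computable weights, that bounds the constants in (1);
- a rational $\rho_0>0$ such that (F4) applies when $\|\omega\|<\rho_0$.

A *name* of $\omega$ is a sequence of finitely supported rational vectors $\omega^{(j)}$ with $\|\omega-\omega^{(j)}\|<2^{-j}$. **Until Section 5.2, $\omega$ is regular, $\|\omega\|<\rho_0$, and "computable" means uniformly computable from the triangulation and a name of $\omega$.** The letter $C$ denotes constants computable from these data and from quantities already fixed. This includes the constants in the Sobolev and elliptic estimates (Appendix A.3).

A set is *effectively open* if it is an enumerable union of basic balls, and *effectively closed* if its complement is effectively open. A compact set is *computably compact* if its finite covers by basic balls can be enumerated [We00]. Finite products and effectively closed subsets of computably compact sets are computably compact. Projection along a computably compact factor preserves effective closedness. Every completeness argument below uses the following immediate consequence of the definitions.

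**Lemma 3.1** (search principle). *If $K$ is computably compact and $O$ is effectively open, then $K\subseteq O$ is semidecidable. In particular, so is $K=\emptyset$.*

On a compact cylinder or a finite union of closed balls, closed balls of $L^8_1$ or of Lipschitz functions are computably compact in $C^0$. Closed balls of $L^2_1$ are computably compact in $L^2$. This follows from the Morrey and Poincaré inequalities.

For continuous $A$, the distributions $F_A$, $\dot A$ and $S(A)$ depend computably on $A$. Testing against explicit forms shows that $S(A)=0$ is effectively closed, as are non-strict upper bounds on $L^p$ norms of these distributions.

Fix an explicit bump function $\chi\ge0$ of integral 1, supported in $[-\frac12,\frac12]$, and put
$$\bar{\mathcal L}_s(A)=\int\chi(t-s)\,\mathcal L(B(t))\,dt.$$
On a bounded subset of $L^8_1$ this is computable in the $C^0$ topology, since integration by parts makes it Lipschitz there.

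Finally, let $d(B,B')=\inf_u\|u\cdot B-B'\|_2$, taken over gauge transformations of class $L^2_1$. The norm being minimized equals that of the covariant derivative of $u$ formed from $B$ and $B'$. Hence the relevant $u$ lie in a computably compact set, and $d\le\varepsilon$ is effectively closed. Distinct critical orbits have positive distance, and this is semidecidable.

## 4 Completeness Under Curvature Constraints

This section lists all trajectories under the assumption that a concentration scale and a time bound are supplied. Section 5 removes the assumption.

### 4.1 Bounded Gauges

For each sufficiently small $r$ with $1/r\in\mathbb N$, fix an explicit $r$-dense, $r/4$-separated net in $\mathbb R\times Y$. Take it invariant under integer translations, with rational time coordinates. The geodesic balls $B(x,2r)$ around its points have multiplicity at most a universal $N_0$.

A net point $x$ is *bad for $A$ at scale $r$* if $\int_{B(x,2r)}|F_A|^2>\varepsilon_0$. We only use $r\le r_0$, where $r_0<1/10$ is so small that (F1) applies after rescaling and $2C_1^2\operatorname{vol}B(x,2r)\le\varepsilon_0/4$. Under (2), the ball around a bad point then has energy greater than
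$$\eta:=\varepsilon_0/4.$$

**Lemma 4.1** (effective Uhlenbeck gauge). *Given $r$ and finitely many net points $x_i$, one can compute $C$ with the following property. Suppose $A$ satisfies (2) on the balls $B(x_i,2r)$ and no $x_i$ is bad. Then on the union of the closed balls $\bar B(x_i,r)$, the connection $A$ is gauge equivalent to $B_0+a$ with $\|a\|_{L^8_1}\le C$.*

*Proof.* Fix trivializations of $E$ over $U_i=B(x_i,3r/2)$, with transition functions $g^0_{ij}$. By (F1), $A$ has local gauges bounded in $L^8_1(U_i)$. Their transition functions $g_{ij}$ satisfy $\det g_{ij}=\det g^0_{ij}$. The change-of-gauge formula bounds them in $L^8_2$ and in the Lipschitz norm.

Let $\mathcal T$ be the set of all unitary cocycles with these determinants and this Lipschitz bound. It is computably compact: extend the entries to Lipschitz functions on the whole region, and impose the cocycle identities on the open overlaps.

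The open manifold $U=\bigcup U_i$ has $H^4(U;\mathbb Z)=0$, and $SU(2)$ is 2-connected. So each $g\in\mathcal T$ is isomorphic to $g^0$ by a map of determinant one. Approximating the isomorphism gives explicit $SU(2)$-valued maps $v_i$ with
$$|g^0_{ij}v_jg_{ji}-v_i|<1/10$$
in operator norm on the overlaps of the closed balls of radius $5r/4$. This condition on $g$ is effectively open. By Lemma 3.1 we find finitely many tuples $(v_i)$, one of which works for each $g\in\mathcal T$.

Take a partition of unity $(\chi_j)$ supported in the balls of radius $5r/4$, and set
$$y_i=\sum_j\chi_j\,g^0_{ij}v_jg_{ji}.$$
This is a convex combination of unit quaternions within $1/10$ of $v_i$. Hence $u_i=y_i/|y_i|$ lies in $SU(2)$. The cocycle identities give $u_ig_{ik}=g^0_{ik}u_k$ exactly. The $u_i$ have computable $L^8_2$ bounds, so they patch the local gauges into the required one. ∎

### 4.2 Certified Approximants

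Critical points and trajectories are treated together, on $Z=Y$ and on $Z=\mathbb R\times Y$. We use the spaces
$$\mathcal N=L^2\cap L^6,\qquad \mathcal W=L^2_1\cap L^3_1,\qquad \mathcal R=L^2\cap L^3.$$
In both cases $\mathcal W\subset\mathcal N$, and multiplication is bounded from $\mathcal N\times\mathcal N$ to $\mathcal R$.

On the cylinder, fix smooth irreducible critical points $\alpha,\beta$, computable in $C^0\cap L^3_1$, with $\mathrm{gr}\,\alpha-\mathrm{gr}\,\beta=1$. Fix a rational $h\in(\mathcal L(\beta),\mathcal L(\alpha))$ that is not a critical value, and put $P(A)=\bar{\mathcal L}_0(A)-h$.

Under translation of a trajectory, $P$ has derivative $-\int\chi\|g(B)\|_2^2\,dt$. This is strictly negative where $P=0$, since otherwise $h$ would be a critical value. So every trajectory from $\alpha$ to $\beta$ has exactly one translate with $P=0$, called *normalized*.

**Definition 4.2** (approximant). An approximant on $Y$ is an explicit connection. An approximant on $\mathbb R\times Y$ is a connection $A=(1-\zeta(t))\alpha+\zeta(t)\beta+a_0$. Here $\zeta$ is a fixed step function rising smoothly from 0 to 1 on $[0,1]$, and $a_0$ is explicit with compact support. For $a=(b,\xi)$, put
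$$\Psi_A(a)=\big(S(A+b+\xi\,dt),\ -d_A^*a,\ P(A+b+\xi\,dt)\big).$$
On $Y$, time derivatives and the third component are omitted, and the second component is $-d_A^*b$.

The derivative $\mathbf D_A$ of $\Psi_A$ at zero is $H_A$ on $Y$. On the cylinder it is $(D_A,\ell_A)$, where $\ell_A(b,\xi)=\int\chi\langle g(B),b\rangle\,dt$. It has index zero in both cases. Write
$$\sigma(\mathbf D)=\inf_{v\ne0}\|\mathbf Dv\|_2/\|v\|_2 .$$
By (1), $D_A=\partial_t+H_0+K(t)$ with $K(t)$ bounded on $L^2$ and $L^3$. Let $k$ be a bound for $\|A-B_0\|_\infty$, $\|K\|$ and $\|\ell_A\|$.

**Lemma 4.3** (linear theory). *Let $\mathbf D$ be the operator of an approximant, or $H_\gamma$ for a connection $\gamma$ computable in $C^0$.*

1. *The rationals below $\sigma(\mathbf D)$ can be enumerated.*
2. *Suppose $0<\sigma\le\sigma(\mathbf D)$ and $\Lambda>k+4k^2/\sigma$. Let $p$ be the spectral projection of $H_0$ for $[-\Lambda,\Lambda]$. Then the linear homotopy from $(K,\ell)$ to $(pKp,\ell p)$ passes through invertible operators.*

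*Proof.* (1) On $Y$, the unit vectors $v$ with $\|\mathbf Dv\|_2\le s$ are bounded in $L^2_1$. They form a computably compact subset of $L^2$, which is empty exactly when $s<\sigma(\mathbf D)$. Lemma 3.1 applies. On the cylinder, the same argument handles the infimum $\sigma_R$ over $v$ supported in $|t|\le R$.

Suppose $A$ is constant for $|t|\ge T\ge1$. Choose functions of $t$ with $\zeta_-^2+\zeta_0^2+\zeta_+^2=1$, where $\zeta_0=1$ on $[-T,T]$ and $\zeta_0=0$ outside $[-R,R]$. The usual localization identity is
$$\sum_i\|\mathbf D(\zeta_iv)\|_2^2=\|\mathbf Dv\|_2^2+\sum_i\|\zeta_i'v\|_2^2 .$$
On the ends, $\|\mathbf Dv\|_2^2=\|\partial_tv\|_2^2+\|Hv\|_2^2$ with $H=H_\alpha$ or $H_\beta$. Thus, for $m_R=\min(\sigma_R,\sigma(H_\alpha),\sigma(H_\beta))$,
$$m_R^2-C/(R-T)^2\le\sigma(\mathbf D)^2\le m_R^2 .$$
The upper bound uses slowly varying test functions far out on the ends. Letting $R$ grow proves (1).

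(2) Split into the ranges of $p$ and $1-p$, placing the row $\ell$ with the former. Throughout the homotopy, the high block has an inverse of norm at most $1/(\Lambda-k)$. The Schur complement therefore differs from the fixed low block by at most $2k^2/(\Lambda-k)<\sigma/2$. At the start of the homotopy its inverse is a block of $\mathbf D^{-1}$, so has norm at most $1/\sigma$. It consequently stays invertible. ∎

The next theorem provides the tube around an approximant.

**Theorem 4.4** (certified approximants). *From $k$ and a rational $0<\sigma<\sigma(\mathbf D_A)$ one can compute $\rho>0$, depending on $A$ only through $k$ and $\sigma$, such that $\|\Psi_A(0)\|_{\mathcal R}<\rho$ implies the following.*

1. *There is a critical point, respectively a normalized trajectory, $A^\sharp$, with $A^\sharp-A$ computable in $\mathcal W$.*
2. *The operators $\mathbf D$ are invertible along the segment from $A$ to $A^\sharp$.*
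3. *Every critical point, respectively normalized trajectory, that has a gauge transform within $\rho$ of $A$ in $\mathcal N$ is gauge equivalent to $A^\sharp$.*

*Conversely, every irreducible critical point and every normalized trajectory is, in a suitable gauge, a limit in $\mathcal W\cap C^0$ of approximants that satisfy the hypothesis with the same $k$ and $\sigma$.*

Such an approximant, together with $k$ and $\sigma$, is called *certified*. By Lemma 4.3, certified approximants can be enumerated.

*Proof.* **Existence.** Write $\Psi_A(a)=\Psi_A(0)+\mathbf Da+Q(a)$. By (1) and Hölder's inequality, on the unit ball of $\mathcal W$,
$$\|Q(a)-Q(a')\|_{\mathcal R}\le C(\|a\|_{\mathcal W}+\|a'\|_{\mathcal W})\|a-a'\|_{\mathcal W}.$$
The first two components also satisfy $\|Q(a)\|_{\mathcal R}\le C\|a\|_{\mathcal N}^2$.

The operator $\mathbf D$ has index zero and is bounded below, so it is invertible. Elliptic estimates bound its inverse first into $L^2_1\subset L^3$ and then into $L^3_1$. Thus $\mathbf D^{-1}:\mathcal R\to\mathcal W$ has norm at most $C$. It is computable, by searching for explicit preimages with small residual.

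For small $\rho$, the map $a\mapsto-\mathbf D^{-1}(\Psi_A(0)+Q(a))$ is a contraction of a ball in $\mathcal W$ of computable radius $\rho_1$. Its fixed point $a^\sharp$ is computable and has norm at most $C\rho$. It is the only zero of $\Psi_A$ in that ball, and it is smooth by (F3).

On the cylinder, $A^\sharp=A+a^\sharp$ is a normalized trajectory. On $Y$, the equation reads $g(A+b)=d_{A+b}\xi$. Its two sides are orthogonal by gauge invariance, so $A^\sharp=A+b$ is critical. Along the segment, $\mathbf D$ changes by at most $C\rho$ as an operator $L^2_1\to L^2$. This proves (1) and (2).

**Coulomb gauge.** Since $\|\mathbf D(0,\xi)\|_2=\|d_A\xi\|_2$, we have $\|d_A\xi\|_2\ge\sigma\|\xi\|_2$. Hence $G=\Delta_A^{-1}d_A^*$ is bounded from $L^2$ to $L^2_1$. Apply the divergence-form $L^p$ estimate for the Laplacian with $p=4$, and then with $p=6$. This bounds $G$ from $\mathcal N$ to $L^2_1\cap L^6_1$, which embeds in $C^0$.

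The gauge transformation $e^\xi$ sends $A+a$ to $A+a-d_A\xi+N(\xi,a)$, where $|N|\le C|\xi|(|a|+|d_A\xi|)$. The remainder satisfies the corresponding Lipschitz bound. So $\xi\mapsto G(a+N(\xi,a))$ is a contraction when $\|a\|_{\mathcal N}$ is below a computable threshold. Its fixed point gives a gauge transform $A+a'$ with
$$d_A^*a'=0,\qquad \|a'\|_{\mathcal N}\le C\|a\|_{\mathcal N}.\tag{3}$$

**Uniqueness.** Apply (3) to a solution as in statement (3) of the theorem. The first two components of $\Psi_A(a')$ vanish, so elliptic regularity gives $a'\in\mathcal W$ and
$$\|a'\|_{\mathcal W}\le C\big(\|\Psi_A(0)\|_{\mathcal R}+\|a'\|_{\mathcal N}\big)\le C\rho .$$
On the cylinder, $P(A+a')$ lies in $\kappa\mathbb Z$ and has size at most $C\rho$, so it is zero. For $C\rho<\rho_1$ it follows that $a'=a^\sharp$.

**Converse.** At an exact solution $\mathbf D$ is invertible. On the cylinder this follows from (F4) and $\ell(\dot A,0)<0$. By exponential decay, the solution is a limit of approximants in $\mathcal W\cap C^0$. Along such a sequence $k$ stays bounded, $\sigma(\mathbf D)$ converges, and the residual tends to zero. ∎

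### 4.3 Critical Points and Tails

**Proposition 4.5** (generators). *One can compute a list containing exactly one representative of each critical orbit. The representatives are smooth and computable in $C^0\cap L^3_1$. Representatives of all lifts, their values of $\mathcal L$, and their gradings are computable.*

*Proof.* A critical point, viewed as a constant solution, has no bad points. Lemma 4.1 puts it in a computably compact set $K$ of zero-energy solutions on $[-1,1]\times Y$.

A certified approximant $A$ determines an effectively open subset of $K$: those members whose slice at time zero is within $\rho$ of $A$ in $\mathcal N$, after some explicit gauge transformation. By Theorem 4.4, all these slices belong to one orbit. For a homology sphere, $\theta$ has such a neighbourhood too. The proof of (3) applies with $\xi$ orthogonal to the constants, and $H_\theta b+Q(b)=0$ then forces a small $b$ to vanish.

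Search for finitely many of these sets that cover $K$ and whose critical points have pairwise positive distance $d$. Both conditions are semidecidable. The converse in Theorem 4.4 shows that the search succeeds.

For an irreducible representative $A+b$, we have $b\in L^3_1\subset L^8$. The equation then gives a computable bound in $L^4_1$, which embeds in a Hölder space. Interpolation makes $b$ computable in $C^0$.

Find an explicit gauge transformation $u_1$ of degree one by computing its effect on $\mathrm{CS}$. Its powers produce all lifts. For finitely many lifts, choose a common $\Lambda$ as in Lemma 4.3, with $\pm\Lambda$ outside the spectrum of $H_0$. By that lemma, $\mathrm{gr}\,\gamma$ equals the number of negative eigenvalues of $pH_\gamma p$ on the range of $p$, up to a common shift. These are computable invertible symmetric matrices (Appendix A.4), so the numbers are computable. ∎

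**Lemma 4.6** (quiet windows). *Given $\varepsilon>0$, one can compute $\delta>0$ with the following property. For every solution on $[-1,1]\times Y$ of energy at most $\delta$, there is a critical point $\gamma$ with*
$$\|B(0)-\gamma\|_{\mathcal N}<\varepsilon,\qquad|\mathcal L(B(0))-\mathcal L(\gamma)|<\varepsilon .$$

*Proof.* For $\delta<\eta$ there are no bad balls inside the window. Lemma 4.1 gives a bounded gauge on $[-\frac12,\frac12]\times Y$. Let $K_\delta$ be the computably compact set of solutions there with that bound and energy at most $\delta$.

Let $O$ consist of the $A$ for which some explicit $u$ on $Y$ and some listed critical point $\gamma$ satisfy $\|u\cdot B(0)-\gamma\|_{\mathcal N}<\varepsilon$ and $|\bar{\mathcal L}_0(u\cdot A)-\mathcal L(\gamma)|<\varepsilon/2$. This set is effectively open and contains $\bigcap_\delta K_\delta$. So Lemma 3.1 finds $\delta<\varepsilon/2$ with $K_\delta\subset O$. Finally, $|\mathcal L(B(0))-\bar{\mathcal L}_0(A)|\le\delta$. ∎

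Compute a lower bound $d_*>0$ for the distances between distinct critical orbits. Let $\delta_*<\eta$ be given by Lemma 4.6 for $\varepsilon=d_*/4$. Continuity of the slices yields:

> **(Q)** If all windows $[t-1,t+1]$, for $t$ in an interval, have energy at most $\delta_*$, then the slices $B(t)$ stay within $d_*/4$ of one critical orbit.

In particular, a trajectory between distinct orbits has energy greater than $\delta_*$.

**Lemma 4.7** (tails). *After a computable decrease of $\delta_*$, there are computable $C,\nu>0$ with the following property. Suppose a trajectory has an irreducible limit at $+\infty$ and energy at most $\delta_*$ on $[0,\infty)$. Then in temporal gauge*
$$\|B(t)-B(\infty)\|_{\mathcal N}\le Ce^{-\nu t}\qquad(t\ge2).$$
*The same holds with time reversed.*

*Proof.* Let $\gamma$ be the listed representative of the limit orbit. By Lemma 4.6, (Q) and (3), each slice with $t\ge1$ is gauge equivalent to $\gamma+b$ with $d_\gamma^*b=0$. Decreasing $\delta_*$ makes $\|b\|_{\mathcal N}$ as small as required. Invertibility of $H_\gamma$ gives
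$$\|b\|_{L^2_1}\le C\|g(B)\|_2+C\|b\|_{\mathcal N}\|b\|_{L^2_1}.$$
Absorbing the last term and using Taylor's formula yields $|\mathcal L(\gamma+b)-\mathcal L(\gamma)|\le C\|g(B)\|_2^2$.

Let $\mathcal E(t)$ be the energy on $[t,\infty)$. It is congruent to $\mathcal L(\gamma+b)-\mathcal L(\gamma)$ modulo $\kappa$, and lies in $[0,1]$. Hence $\mathcal E\le C\|g(B)\|_2^2=-C\mathcal E'$, so $\mathcal E$ decays exponentially.

Lemma 4.1 bounds $\dot A$ in $L^8$ on each unit window. By interpolation its $L^6$ norms on those windows decay exponentially. In temporal gauge $\partial_tB=\dot A$, and integration proves the claim. ∎

### 4.4 Counting Trajectories

Let $\alpha,\beta,h$ be as in Section 4.2. A pair $(r,T)$ is a *curvature constraint* if every normalized trajectory from $\alpha$ to $\beta$ has no bad point at scale $r$, and has energy at most $\delta_*$ on each of $(-\infty,-T]$ and $[T,\infty)$.

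**Theorem 4.8** (completeness under curvature constraints). *From a curvature constraint one can compute certified approximants $A_1,\dots,A_s$ such that each normalized trajectory is gauge equivalent to exactly one $A_i^\sharp$.*

*Proof.* **Step 1: closeness on a finite window suffices.** Let $A$ be certified with radius $\rho$. We will compute $\rho'>0$ and $n_0$ from $\rho$, $T$, $\alpha$ and $\beta$. Consider an integer $n\ge n_0$ for which
$$\|A-\alpha\|_{\mathcal N(t\le-n)}<\rho',\qquad\|A-\beta\|_{\mathcal N(t\ge n)}<\rho'.\tag{4}$$
Let $O(A,n)$ consist of the connections $A'$ on $[-n,n]\times Y$ such that, after some explicit gauge transformation,
$$\|A'-A\|_{\mathcal N}<\rho',\qquad\|B'(-n)-\alpha\|_{\mathcal N}<\rho',\qquad\|B'(n)-\beta\|_{\mathcal N}<\rho'.$$
This set is effectively open in $C^0$ and is gauge invariant, because explicit gauge transformations are $C^1$-dense.

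Suppose a normalized trajectory $A'$ restricts to a member of $O(A,n)$. Continue it in temporal gauge for $t\ge n$, with limit $\beta'$. By Lemma 4.7, we can choose $n_0$ so that $B'-\beta'$ has norm below $\rho'$, both on the slice $t=n$ and on $[n,\infty)\times Y$.

Then $\beta'=v\cdot\beta$ with $\|d_\beta v\|_{\mathcal N}<2\rho'$. Split $v$ into its scalar part and its part $v_1$ in $\mathfrak g$. The inequality $\sigma(H_\beta)\|v_1\|_2\le\|d_\beta v_1\|_2$ and Sobolev embedding make $v_1$ of size $C\rho'$ in $L^6_1(Y)\subset C^0$. Since $Y$ is connected, $v=\pm e^\xi$ with $\|\xi\|_{L^6_1}\le C\rho'$.

Apply the gauge transformation $e^{-\zeta(t-n)\xi}$, and treat the other end likewise. Together with (4), this gives $\|A'-A\|_{\mathcal N}\le C\rho'$ on the whole cylinder. Choose $\rho'$ with $C\rho'<\rho$. Theorem 4.4 then shows that $A'$ is gauge equivalent to $A^\sharp$.

Conversely, every normalized trajectory lies in some such $O(A,n)$. Indeed, the converse in Theorem 4.4 provides approximants with a common $\rho$. Choose $n$ so that the tails of the trajectory are small, and then choose $A$ close enough to it.

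**Step 2: compact families containing all trajectories.** For $m\ge T+3$, Lemma 4.1 bounds every normalized trajectory in $L^8_1$ on $[-m,m]\times Y$, in some gauge. We may arrange that the gauge transformation has degree zero, by composing with a power of $u_1$. The exponent is computably bounded, because $\bar{\mathcal L}_0$ is bounded on the resulting bounded set.

Let $K_m$ consist of the solutions on $[-m,m]\times Y$ with the resulting bound and with these properties:

- No net ball $B(x,2r)$ inside the window is bad, and $P=0$.
- The energy on each of $[-m,-T]$ and $[T,m]$ is at most $\delta_*$.
- The slice at $-T-1$ is within $d_*/4$ of $\alpha$ in the distance $d$, and $|\bar{\mathcal L}_{-T-1}-\mathcal L(\alpha)|\le1$.
- The same holds at $T+1$ with $\beta$.

The set $K_m$ is computably compact and contains a representative of every normalized trajectory.

Any sequence of members of $K_m$ with $m\to\infty$ has a subsequence converging locally uniformly, modulo degree-zero gauge transformations, by Lemma 4.1. The limit is a trajectory with $P=0$. By (Q), its limiting orbits are those of $\alpha$ and $\beta$. The conditions on $\bar{\mathcal L}$ identify the lifts as $\alpha$ and $\beta$.

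There are finitely many normalized trajectories. If sets $O(A_i,n_i)$ contain all of them, then these sets cover the restrictions of $K_m$ for all large $m$.

**Step 3: distinctness.** Gauge inequivalence of $A_i^\sharp$ and $A_j^\sharp$ is semidecidable. The gauge transformations between their restrictions to $[-n,n]\times Y$ form a computably compact subset of $L^2$. If this set is nonempty for every $n$, a diagonal argument gives a global gauge transformation. So inequivalence means that it is empty for some $n$.

Now search for $m$ and a finite, possibly empty, list of pairs $(A_i,n_i)$ as in Step 1, with $n_i\le m$. Require that the $O(A_i,n_i)$ cover $K_m$ and that the $A_i^\sharp$ are pairwise inequivalent. Steps 1–3 show that the search terminates and that any list it finds is correct. ∎

The signs reduce to finite-dimensional initial value problems.

**Proposition 4.9** (signs). *Given finitely many irreducible lifts and the lists of Theorem 4.8 between them, one can compute the signs of all these trajectories for a coherent orientation.*

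*Proof.* Choose one $\Lambda$ satisfying Lemma 4.3(2) for all the operators $H_\gamma$ and $\mathbf D_{A_i}$ involved. Let $N_\gamma$ be the negative eigenspace of $pH_\gamma p$, and orient it by a computed basis.

For any connection from $\alpha$ to $\beta$, truncating $K$ is a homotopy through Fredholm operators, because the limiting operators stay invertible. Its endpoint is the sum of an invertible operator and
$$M=\partial_t+p(H_0+K(t))p .$$
The determinant line of $M$ is canonically $\det N_\alpha\otimes(\det N_\beta)^*$, compatibly with gluing, as in finite-dimensional Morse theory [FH93]. Truncation also commutes with gluing. Our choices therefore define a coherent orientation.

For a trajectory, the direction $(\dot A,0)$ in $\ker D$ is the one on which $-\ell$ is positive. The operator $(D,\ell)$ remains invertible from $A_i^\sharp$ to $A_i$ by Theorem 4.4, and during truncation by Lemma 4.3. So the sign can be read from $(M,\ell p)$.

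Choose $R\ge1$ such that $A_i$ is constant for $|t|\ge R$. For $y\in N_\alpha$, solve $My(\cdot)=0$ on $[-R,R]$ with $y(-R)=y$. The map
$$N_\alpha\longrightarrow\mathbb R\oplus N_\beta,\qquad y\longmapsto\big(-\ell(y(\cdot)),\ \mathrm{pr}_{N_\beta}\,y(R)\big)$$
is an isomorphism, since $(M,\ell p)$ is invertible. The required sign is that of its determinant. Ordering conventions can change each differential by an overall sign, which does not affect homology.

The determinant is a nonzero real number obtained from a computable linear initial value problem on a compact interval. Its sign is therefore computable. ∎

## 5 Proving Curvature Constraints and Computability

### 5.1 Excluding Bubbling and Breaking

**Theorem 5.1** (provable curvature constraints). *For all $\alpha,\beta,h$ as in Section 4.2, one can compute a curvature constraint.*

A search through concentrated instantons cannot prove this, because they do not form a compact family. Instead we cut out the regions of concentration. At each fixed scale, what remains does lie in a computably compact family. If a bubble was removed, the remainder has too little energy to connect its endpoints, and this impossibility is detected at a finite scale.

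For distinct critical orbits $\gamma,\gamma'$, including $\theta$, define
$$e(\gamma,\gamma')=\min\{\mathcal L(\tilde\gamma)-\mathcal L(\tilde\gamma'):\ \tilde\gamma,\tilde\gamma'\text{ are lifts with }\mathrm{gr}\,\tilde\gamma>\mathrm{gr}\,\tilde\gamma'\}.$$
These numbers are computable by Proposition 4.5. The periodicity in (F4) gives two consequences:

- If $\mathcal L(\tilde\gamma)-\mathcal L(\tilde\gamma')>e(\gamma,\gamma')-\kappa$, then $\mathrm{gr}\,\tilde\gamma>\mathrm{gr}\,\tilde\gamma'$.
- If the grading difference is 1, the difference in $\mathcal L$ equals $e(\gamma,\gamma')$.

Fix a positive rational $\bar e$ above all these numbers, and an integer $N\ge N_0\bar e/\eta$. A trajectory of energy at most $\bar e$ has at most $N$ bad points at any scale.

For $m\ge1$, choose $r_m\le\min(r_0,1/m)$. Choose $\delta_m<\min(\delta_*,1/m)$ satisfying Lemma 4.6 for $\varepsilon=1/m$. Put $L_m=\lceil4\bar e/\delta_m\rceil+1$.

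**Definition 5.2** (perforated trajectory). A perforated trajectory of order $m$ from $\gamma$ to $\gamma'\ne\gamma$ consists of the following data:

- an integer $1\le L\le L_m$;
- a set $J$ of at most $N$ net points at scale $r_m$, whose closed balls of radius $2r_m$, the *holes*, lie in $(1,L-1)\times Y$;
- a connection $A$ on the union of the closed $r_m$-balls around the remaining net points with time coordinate in $[-1-r_m,L+1+r_m]$, obeying the bound of Lemma 4.1 for those points.

Let $\Omega$ be $(-1,L+1)\times Y$ minus the holes. The connection must satisfy:

1. Inequality (2) holds on $\Omega$, and $S(A)=0$ at all times in $(-1,L+1)$ whose slice misses the holes.
2. The windows $[-1,1]$ and $[L-1,L+1]$ each have energy at most $\delta_m$. Also $d(B(0),\gamma)\le1/m$ and $d(B(L),\gamma')\le1/m$.
3. The energy on $\Omega$ is at most $e(\gamma,\gamma')-\eta$.

The equation is imposed only on complete slices because $V$ involves holonomy around loops in $Y$. On the other slices, the local inequality (2) is enough.

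For fixed $m$, perforated trajectories form a finite union of computably compact sets. Their nonexistence is therefore semidecidable.

**Lemma 5.3.** *For all sufficiently large $m$, there is no perforated trajectory of order $m$.*

*Proof.* Suppose otherwise. After passing to a subsequence, there are perforated trajectories $A_m$ with $m\to\infty$, between fixed orbits $\gamma\ne\gamma'$.

Mark the two integers $0$ and $L$. Also mark each integer $j\in[0,L]$ for which the window $[j-2,j+2]$ meets a hole or has energy greater than $\delta_*$ within $\Omega$. The number of marks is bounded independently of $m$. Passing to a further subsequence, group the marks into a fixed number of clusters, with bounded diameters and mutual distances tending to infinity.

Translate one cluster to bounded times. The holes shrink to points, so (F2) gives a limit away from a finite set. Near any slice missing this set, the convergence is uniform. By (1), the perturbation terms converge there, so the limit satisfies $S=0$ at almost all times. By (F2) and (F3) it extends to a smooth solution.

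If the cluster contains $0$ or $L$, condition 2 makes the limit constant on the corresponding end window, with orbit $\gamma$ or $\gamma'$ respectively. Extend it constantly beyond that end. In every case we obtain a trajectory.

Between consecutive clusters, (Q) keeps the slices of $A_m$ within $d_*/4$ of one orbit. That orbit is the right limit of one limiting trajectory and the left limit of the next. So the limits form a chain from $\gamma$ to $\gamma'$.

Energy is weakly lower semicontinuous, and the clusters separate. The total energy of the chain is therefore at most $e(\gamma,\gamma')-\eta$. On the other hand, $\gamma\ne\gamma'$, so some member is nonconstant. Lift the chain successively. By (F4) the grading strictly drops, so the total energy is at least $e(\gamma,\gamma')$. This is a contradiction. ∎

*Proof of Theorem 5.1.* By Lemmas 3.1 and 5.3, we can find $m\ge4$ for which no perforated trajectory of order $m$ exists and
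$$1/m<\min\{\delta_*,\ \mathcal L(\alpha)-h,\ h-\mathcal L(\beta)\}.$$
We claim that $(r_m,L_m+1)$ is a curvature constraint. Let $A$ be a normalized trajectory from $\alpha$ to $\beta$. Its energy is $e(\alpha,\beta)\le\bar e$.

Call an integer $n$ *quiet* if the energy on $[n-2,n+2]$ is at most $\delta_m$. At most $4\bar e/\delta_m$ integers are not quiet, so consecutive quiet integers differ by at most $L_m$. For each quiet $n$, Lemma 4.6 supplies a lift $\lambda_n$ within $1/m$ of $B(n)$, both in $\mathcal N$ and in the value of $\mathcal L$. Take $\lambda_n=\alpha$ for $n\ll0$ and $\lambda_n=\beta$ for $n\gg0$.

Let $n<n'$ be consecutive quiet integers with $\lambda_n\ne\lambda_{n'}$. We show that $\mathrm{gr}\,\lambda_n>\mathrm{gr}\,\lambda_{n'}$.

If the two lifts have the same orbit, their difference in $\mathcal L$ is a nonzero multiple of $\kappa$ and is at least $-2/m$. It is therefore positive, and the grading drops.

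Suppose they have distinct orbits $\gamma,\gamma'$. Translate $n$ to zero and remove the balls around the bad points of the segment. These avoid the two quiet end windows, since a bad ball has energy greater than $\eta>\delta_m$. In the gauge of Lemma 4.1, the result meets every requirement of Definition 5.2 except possibly condition 3. As no perforated trajectory exists,
$$\int_\Omega|\dot A|^2>e(\gamma,\gamma')-\eta.\tag{5}$$
Accounting for the end windows and the errors in $\mathcal L$ gives
$$\mathcal L(\lambda_n)-\mathcal L(\lambda_{n'})>e(\gamma,\gamma')-\eta-4/m>e(\gamma,\gamma')-\kappa .$$
Again the grading drops.

The total drop is 1. Hence the lift changes exactly once, from $\lambda_n=\alpha$ to $\lambda_{n'}=\beta$. The energy before $n$ and the energy after $n'$ are each at most $1/m<\delta_*$, so these parts contain no bad ball. By (5), the holes between $n$ and $n'$ contain less than $\eta$ of the total energy $e(\alpha,\beta)$. So there are no holes either, and $A$ has no bad point at scale $r_m$.

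Finally, $\mathcal L(B(t))>h$ for $t\le n$, and $\mathcal L(B(t))<h$ for $t\ge n'$. Since $P(A)=0$, the interval $[n,n']$ meets the support of $\chi$. It is therefore contained in $[-L_m-1,L_m+1]$. ∎

### 5.2 The Algorithm

It remains to dispense with the name of a regular perturbation. A terminating computation reads only finitely much of a name, and regular perturbations are dense.

**Theorem 5.4** (computability of instanton homology). *There is an algorithm that takes a triangulated closed connected oriented three-manifold $Y$ and an integral cocycle $w$, with $(Y,w)$ admissible, and computes $I_*(Y,w;\mathbb Z)$ as a relatively $\mathbb Z/8$-graded abelian group.*

*Proof.* First suppose that a name of a regular $\omega$ with $\|\omega\|<\rho_0$ is available. Proposition 4.5 lists the irreducible lifts in ten consecutive degrees.

For each pair $\alpha,\beta$ with grading difference 1, verify one of the overlapping inequalities
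$$\mathcal L(\alpha)-\mathcal L(\beta)<\delta_*\qquad\text{or}\qquad\mathcal L(\alpha)-\mathcal L(\beta)>\delta_*/2 .$$
In the first case there is no trajectory, by (Q). In the second, search for a rational $h$ between the two values at positive distance from all critical values. Apply Theorem 5.1 and then Theorem 4.8.

Proposition 4.9 supplies the signs. Smith normal form now gives the homology in eight consecutive degrees. Call this procedure $\mathcal P$. It halts with the correct output on every name of every regular $\omega$ in the ball of radius $\rho_0$.

A finite sequence $\omega^{(1)},\dots,\omega^{(j)}$ of finitely supported rational vectors determines the open set
$$\{\omega:\ \|\omega\|<\rho_0\text{ and }\|\omega-\omega^{(i)}\|<2^{-i}\text{ for }i\le j\}.$$
The sequences for which this set is nonempty can be enumerated, by searching for a finitely supported rational point in it. Run $\mathcal P$ on all of them in parallel, abandoning any run that requests a further term. Return the first output.

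Some run halts, because $\mathcal P$ reads only finitely many terms of a name of a regular perturbation. Conversely, consider any halting run. Its open set contains a regular $\omega$, by (F4) and the density of finitely supported sequences. This $\omega$ has a name beginning with the given sequence. On that name $\mathcal P$ performs the same computation, so the output is correct. ∎

For homology spheres, the procedure also computes $\mathrm{gr}\,\theta$, which fixes Floer's absolute grading.

**Corollary 5.5.** *Framed instanton homology $I^\#(Y;\mathbb Z)$ is computable for every closed connected oriented three-manifold. In particular, it is decidable whether $Y$ is an instanton L-space, over $\mathbb Q$ or over any given finite field. The dimension of instanton knot homology $KHI(K)$ is computable from a diagram of a knot $K\subset S^3$.*

*Proof.* The group $I^\#(Y)$ is the sum of four consecutive degrees of $I_*(Y\#T^3,w)$, where $w$ is dual to a circle factor of $T^3$ [KM11b, Sc15]. Field coefficients follow from the universal coefficient theorem.

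The dimension of $KHI(K)$ is half the rank of the instanton homology of its genus-one closure, with the standard admissible bundle [KM10; KM11b, §5]. This closure is obtained by gluing the knot exterior to the product of a circle and a once-punctured torus. Both manifolds can be triangulated effectively. ∎

## 6 Conclusion

Instanton Floer homology over the integers can be computed from a triangulation. Certified approximants establish the existence, local uniqueness and sign of each instanton. Perforated trajectories provide the bounds needed to show that the list is complete. Density of regular perturbations removes the need to exhibit one.

Natural next questions are whether the same approach computes cobordism maps and Donaldson invariants, and whether the searches admit useful complexity bounds.

## Appendix A. Explicit Models and Constants

**A.1 The manifold and the bundle.** A closed oriented three-manifold is parallelizable, so it embeds in a Euclidean space with trivial normal bundle. Approximate a smooth defining map in $C^1$ by a polynomial map with rational coefficients. This exhibits $Y$, up to diffeomorphism, as a compact component of a real algebraic set on which the defining map has full rank [Se36].

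Such components can be enumerated and effectively triangulated [BPR06]. Search for one whose triangulation has a common subdivision with the input. The search terminates and identifies the smooth manifold, by uniqueness of PL and smooth structures in dimension three [Mo52, Mu60]. Transport the orientation and cocycle along the resulting semialgebraic homeomorphism.

Use the induced metric and charts given by coordinate projections. Choose a partition of unity $(\chi_k)$, with computable derivatives, subordinate to the open vertex stars. The transition functions $\exp(2\pi i\sum_k\chi_kw_{ijk})$ define a line bundle with first Chern class $w$, up to a fixed sign convention. Let $E$ be its sum with a trivial line, and patch local connections to obtain $B_0$. For a homology sphere, use the trivial bundle and $\theta$.

Explicit forms are finite sums of rational polynomials in local frames, multiplied by fixed cutoffs. Explicit gauge transformations are nowhere vanishing explicit sections of $\mathbb R\oplus\mathfrak g$, normalized to unit quaternions. Geodesic coordinates are computable by solving the geodesic equation.

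**A.2 Perturbations.** Approximate the maps $q_j$ in the ambient Euclidean space, retract them onto $Y$, and patch them with cutoffs near the base disc. This gives a dense enumerable family of immersions with computable derivatives. Use rational trace polynomials for $\varphi$.

Parallel transport is unitary. The first and second variations of holonomy are therefore bounded by constant multiples of $\int|b|$ and $\int|b|\int|b'|$ along the loop. Hölder's inequality and the change of variables $q_j$ give (1) for each $f_i$, with a computable constant. Choose $w_i\ge1$ above this constant and above $\sup|f_i|$. The weights defining the Banach space in (F3)–(F5) may be taken larger still.

For a computable continuous connection, holonomy solves a linear initial value problem with the compact parameter $z\in D^2$. After polynomial approximation of its coefficients, this is a compact initial value problem in the sense of [PQ24], and Grönwall's inequality controls the approximation. Hence $f$, $V$ and $DV$ are computable from a name of $\omega$.

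To choose $\rho_0$ for a homology sphere, compute $0<\lambda\le\sigma(H_0+\Pi)$ by the first paragraph of the proof of Lemma 4.3. Require $\|DV\|_{L^2\to L^2}\le\lambda/2$. Symmetry gives $V(\theta)=0$. A reducible critical point is gauge equivalent to $\theta+b$ with $b$ abelian and coclosed, so
$$\lambda\|b\|_2\le\|db\|_2=\|V(\theta+b)\|_2\le\tfrac\lambda2\|b\|_2 .$$
Thus $b=0$, and $\theta$ is nondegenerate.

In the other admissible case, construct from a simplicial cocycle a closed 1-form with integral periods that pairs oddly with $w$. The traceless curvature of a reducible connection represents a class congruent to $w$ modulo two. Pairing with this form gives a computable positive lower bound for its supremum norm. Choose $\rho_0$ so that $\|V\|_\infty$ is smaller than that bound.

**A.3 Analytic constants.** The proofs use Sobolev embeddings and $L^p$ estimates for $H_0$, $\partial_t+H_0$ and the Laplacian, for finitely many exponents. Each follows by freezing coefficients on balls of computable radius, applying a Euclidean estimate, and summing with a partition of unity. Estimates on $\mathbb R\times Y$ are sums of estimates on unit windows. The constants are thus computable from finitely many universal Euclidean constants. Rational bounds for those, and valid rational values of $\varepsilon_0$, $C_0$ and $N_0$, are built into the algorithm.

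**A.4 Spectral subspaces.** The resolvent $(H_0+i)^{-1}$ is computable: an explicit $v$ with $\|(H_0+i)v-y\|_2<\varepsilon$ is within $\varepsilon$ of $(H_0+i)^{-1}y$. The resolvent and its adjoint map the unit ball into a computably bounded subset of $L^2_1$. By effective compactness of that set in $L^2$, the resolvent can be approximated in operator norm by computable finite matrices.

Polynomial approximation gives the same property for every computable continuous function of $H_0$ that vanishes at infinity. Applying this to tent functions semidecides that $\pm\Lambda$ lie outside the spectrum. It then computes the projection $p$, its rank, and an orthonormal basis of its range. No individual eigenvalue multiplicity has to be determined.

## References

[ABDS22] A. Alfieri, J. A. Baldwin, I. Dai, S. Sivek. Instanton Floer homology of almost-rational plumbings. *Geom. Topol.* 26 (2022).

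[BGLV24] J. B. van den Berg, M. Gameiro, J.-P. Lessard, R. van der Vorst. Toward computational Morse–Floer homology: forcing results for connecting orbits by computing relative indices of critical points. *Found. Comput. Math.* 24 (2024).

[Bh23] D. Bhat. Surgery exact triangles in instanton theory. arXiv preprint, 2023.

[BLY23] J. A. Baldwin, Z. Li, F. Ye. Sutured instanton homology and Heegaard diagrams. *Compos. Math.* 159 (2023).

[BPR06] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*. Springer, 2006.

[Do02] S. K. Donaldson. *Floer Homology Groups in Yang–Mills Theory*. Cambridge University Press, 2002.

[FH93] A. Floer, H. Hofer. Coherent orientations for periodic orbit problems in symplectic geometry. *Math. Z.* 212 (1993).

[Fl88] A. Floer. An instanton-invariant for 3-manifolds. *Comm. Math. Phys.* 118 (1988).

[FS90] R. Fintushel, R. J. Stern. Instanton homology of Seifert fibred homology three spheres. *Proc. London Math. Soc.* 61 (1990).

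[KLT20] Ç. Kutluhan, Y.-J. Lee, C. H. Taubes. HF = HM, I: Heegaard Floer homology and Seiberg–Witten Floer homology. *Geom. Topol.* 24 (2020).

[KM10] P. B. Kronheimer, T. S. Mrowka. Knots, sutures, and excision. *J. Differential Geom.* 84 (2010).

[KM11a] P. B. Kronheimer, T. S. Mrowka. Knot homology groups from instantons. *J. Topol.* 4 (2011).

[KM11b] P. B. Kronheimer, T. S. Mrowka. Khovanov homology is an unknot-detector. *Publ. Math. IHÉS* 113 (2011).

[Kr05] P. B. Kronheimer. Four-manifold invariants from higher-rank bundles. *J. Differential Geom.* 70 (2005).

[LY22] Z. Li, F. Ye. Knot surgery formulae for instanton Floer homology I: the main theorem. arXiv preprint, 2022.

[Ma26] C. Manolescu. From knots to four-manifolds. arXiv:2601.05425, 2026.

[Mo52] E. E. Moise. Affine structures in 3-manifolds, V. *Ann. of Math.* 56 (1952).

[MOT09] C. Manolescu, P. Ozsváth, D. Thurston. Grid diagrams and Heegaard Floer invariants. arXiv:0910.0078.

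[Mu60] J. Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. *Ann. of Math.* 72 (1960).

[NPW19] M. T. Nakao, M. Plum, Y. Watanabe. *Numerical Verification Methods and Computer-Assisted Proofs for Partial Differential Equations*. Springer, 2019.

[PQ24] A. Platzer, L. Qian. Axiomatization of compact initial value problems: open properties. arXiv preprint, October 2024.

[Sc15] C. Scaduto. Instantons and odd Khovanov homology. *J. Topol.* 8 (2015).

[Se36] H. Seifert. Algebraische Approximation von Mannigfaltigkeiten. *Math. Z.* 41 (1936).

[SW10] S. Sarkar, J. Wang. An algorithm for computing some Heegaard Floer homologies. *Ann. of Math.* 171 (2010).

[Uh82] K. Uhlenbeck. Connections with $L^p$ bounds on curvature. *Comm. Math. Phys.* 83 (1982).

[Uh85] K. Uhlenbeck. The Chern classes of Sobolev connections. *Comm. Math. Phys.* 101 (1985).

[We00] K. Weihrauch. *Computable Analysis*. Springer, 2000.

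[ZM01] P. Zgliczyński, K. Mischaikow. Rigorous numerics for partial differential equations: the Kuramoto–Sivashinsky equation. *Found. Comput. Math.* 1 (2001).
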